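\documentclass[a4paper]{article}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{fact}[subsection]{Fact}
\newenvironment{remark}%
   {\refstepcounter{subsection}\medbreak\noindent{\bf Remark \thesubsection\space}}%
   {\par\medbreak}
\newenvironment{proof}[1][Proof]%
   {\medbreak\noindent{\it #1:\space}}%
   {\par\noindent\vrule height 5pt width 5pt depth 0pt\smallbreak}
\newcommand{\NN}{{\mathbf N}}
\newcommand{\ZZ}{{\mathbf Z}}
\newcommand{\QQ}{{\mathbf Q}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cL}{{\cal L}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Cone}{Cone}

\title{Conic normal form and classification of definable sets up to
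isometry in $p$-optimal fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  We prove that every definable set in a $p$-optimal field is definably
  isometric to a conic complex, a metric space described by finitely many
  Presburger data. Moreover a definable isometry of the ambient space maps
  it onto a semi-algebraic set, so it can be triangulated. We deduce
  Halupczok's conjecture on trees of definable sets, for every prime and in
  every dimension. Then we show that over a $p$-adic field isometric
  definable sets are definably isometric. Together these results classify
  the closed definable subsets of $\ZZ_p^n$ up to definable isometry.
  Finally we prove a $p$-adic version of Hardt's triviality theorem, with
  bi-Lipschitz trivializations. All of this applies to semi-algebraic and
  to subanalytic sets.
\end{abstract}

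\section{Introduction}

This paper takes up the classification of $p$-adic definable sets where
Darni\`ere and Halupczok left it in \cite{DH}, and carries it from definable
bijections, which only remember the dimension, to definable isometries.

Let $K$ be a $p$-adically closed field, with valuation $v$, valuation ring
$R$, uniformizer $\pi$ and value group $\Gamma$. We write
$|a|=|\pi|^{v(a)}$ for the valuation in multiplicative notation, and give
$K^n$ the distance induced by $\|z\|=\max_i|z_i|$. An {\em isometry} is a
bijection which preserves distances. We fix an expansion $(K,\cL)$ of the
ring $K$. ``Definable'' refers to $\cL$ and ``semi-algebraic'' to the language
of rings, both with parameters.

We assume throughout that $(K,\cL)$ is {\em $p$-optimal}. By Theorem~3.2 of
\cite{DH} this amounts to two conditions: it is $P$-minimal in the sense of
\cite{HM} (in every elementarily equivalent structure, the definable subsets
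of the line are semi-algebraic), and it has definable Skolem functions. Both
pass to elementary extensions. The main examples are the pure $p$-adically
closed fields \cite{Dri} and the subanalytic structure on $\QQ_p$
\cite{DD,DHM}.

Cluckers showed that infinite semi-algebraic or subanalytic sets are
classified up to definable bijection by their dimension \cite{Clu01,Clu04}.
This was extended in \cite{DH} to $p$-optimal fields with the Extreme Value
Property, an assumption which Cubides Kovacsics and Delon later proved to be
automatic \cite{CD}. These bijections are built one cell at a time and are in
general not continuous. Two lines of work have aimed at the finer geometry.

The first one is metric. The images of a set $X\subseteq\ZZ_p^n$ in the
$(\ZZ/p^\lambda\ZZ)^n$ form a tree $T(X)$, which determines the closure of $X$
up to isometry. Denef's rationality theorem \cite{Den} counts the nodes of
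$T(X)$, and Loeser asked for a description of the tree itself. In \cite{Hal10}
Halupczok defined a combinatorial class of ``trees of level $d$'' and
conjectured that $T(X)$ is of level $\dim X$ for every semi-algebraic $X$. He
proved this when $\dim X\leq1$, when $n=2$, and under smoothness assumptions.
His t-stratifications \cite{Hal14} later gave it for all $p$ larger than a
bound depending on the formula which defines $X$. That argument goes through
residue characteristic zero, so it does not settle the conjecture for any
given prime.

The second one is topological. Darni\`ere proved in \cite{Dar} a triangulation
theorem for semi-algebraic sets. He asked for its extension to subanalytic sets
and to $p$-optimal structures (Problem~1 there), and left open the $p$-adic
analogue of Hardt's triviality theorem \cite{Har}. Over the real and complex
numbers, tame families are even known to have finitely many bi-Lipschitz types,
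by work of Mostowski, Parusi\'nski and Valette \cite{Mos,Par,Val}.

Our aim is to answer these questions by means of a single normal form, with the
following features:
\begin{enumerate}
  \item It is {\em global}: it describes the distances between points of
    different cells as well as the cells themselves.
  \item It is {\em combinatorial}: apart from finite data, all its parameters
    lie in the value group.
\end{enumerate}

\paragraph{Sources.}
We rely on the cell preparation of \cite{DH}, in one variable only. The idea
that a set whose fibers vary in a Lipschitz way is isometric to a product comes
from Section~3.1 of \cite{Hal10}, and our complexes are modelled on the trees of
that paper. Lemma~\ref{le:displacement} is a weak form of the Jacobian
property, known for semi-algebraic and subanalytic functions from
\cite{CCL,CH}. Lemma~\ref{le:spherical} is the analogue of a result of
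\cite{BH}, and Lemma~\ref{le:absorb} adapts a trick from \cite{CHa}.

\paragraph{Conic complexes.}
Conic complexes are built from points by two operations (see
Section~\ref{se:complexes} for the definition). The {\em join} puts two spaces
at a constant distance from each other. The {\em cone} surrounds a given space
by layers $\Lambda[\gamma]\times Z_\gamma$ at distance $|\pi|^\gamma$, where
$\Lambda[\gamma]$ is a ball of $K$ of radius $|\pi|^{\gamma+M}$ for a fixed
integer $M$, and $Z_\gamma$ is a complex whose data are Presburger functions of
$\gamma$. A complex is a finite union of cells, each given by fixing the first
digits of the coordinates and imposing a Presburger condition on their
valuations. Our first result is (Theorem~\ref{th:normal} and
Corollary~\ref{co:semialg}):

\begin{theorem}\label{th:intro-normal}
  For every definable $X\subseteq K^n$ there are a conic complex $Y$, a
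  definable isometry $\varphi:Y\to K^n$ such that $\varphi^{-1}(X)$ is a union
  of cells, and a semi-algebraic isometry $\psi:Y\to K^n$. In particular a
  definable isometry of $K^n$ maps $X$ onto a semi-algebraic set.
\end{theorem}

The triangulation of definable sets follows at once
(Corollary~\ref{co:triang}).

\paragraph{Classification and triviality.}
The definition of trees of level $d$ is recalled in Section~\ref{se:class},
where we prove (Theorems~\ref{th:trees} and \ref{th:rigid},
Corollary~\ref{co:class}):

\begin{theorem}\label{th:intro-class}
  Assume that $K$ is a finite extension of $\QQ_p$.
  \begin{enumerate}
    \item The tree of a nonempty definable set $X\subseteq R^n$ is of level
      $\dim X$.
    \item Two definable sets which are isometric are definably isometric.
    \item If $K=\QQ_p$, then $X\mapsto T(X)$ induces a bijection from the
      definable isometry classes of closed definable sets
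      $X\subseteq\ZZ_p^n$ of dimension $\leq d$ (with $n$ arbitrary) to the
      isomorphism classes of trees of level $d$ without leaves.
  \end{enumerate}
\end{theorem}

The first point contains Conjecture~1.1 of \cite{Hal10}. In
Section~\ref{se:lip} we let the parameters of a complex vary, and get
(Theorem~\ref{th:hardt}):

\begin{theorem}\label{th:intro-hardt}
  Every definable family of subsets of $K^n$ is trivial over each piece of a
  finite definable partition of its base, by a definable homeomorphism which is
  bi-Lipschitz on each fiber $K^n$. In particular its members have only
  finitely many bi-Lipschitz types.
\end{theorem}

To our knowledge the normal form and Theorems~\ref{th:intro-class} and
\ref{th:intro-hardt} are new already for semi-algebraic sets over $\QQ_p$.
Skolem functions are essential in the proofs, and we claim nothing about
$P$-minimal fields which lack them.

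\paragraph{Notation and known facts.}
For $z\in K^n$ we let $v(z)=\min_iv(z_i)$. Balls are closed and have a radius in
$|K^*|$: in an ultrametric space, $B(c,r)$ is the set of points at distance
$\leq r$ from $c$. Lipschitz constants are taken in $|K^*|$. A bijection is
{\em $\kappa$-bi-Lipschitz} if it and its inverse are $\kappa$-Lipschitz.

For $M\geq1$ let $Q_M$ be the semi-algebraic group denoted $Q_{1,M}^*$ in
\cite{DH}, that is the kernel of the angular component modulo $\pi^M$ (see
\cite{CL}). When $\Gamma=\ZZ$ it is $\pi^\ZZ(1+\pi^MR)$. It has finite index in
$K^*$ and each of its cosets contains a unit. A {\em coset} will always mean a
coset $\Lambda$ of some $Q_M$. For $S\subseteq\Gamma$ we let
\[
  \Lambda[S]=\{t\in\Lambda : v(t)\in S\}.
\]
For every $\gamma\in\Gamma$ the set $\Lambda[\gamma]$ is a ball of radius
$|\pi|^{\gamma+M}$.

{\em Presburger} means definable with parameters in the ordered group $\Gamma$.
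Affine functions have rational slopes. A {\em progression} is a nonempty
interval of a class $c+N\Gamma$, with $N\in\NN^*$. A {\em band} over
$S\subseteq\Gamma^k$ is a subset of $S\times\Gamma$ whose fibers are
progressions in a fixed class, each endpoint being either an affine function on
$S$ or constantly infinite.

\begin{fact}[\cite{Clu03}, Theorems 1 and 6]\label{fa:pres}
  Definable subsets of $\Gamma^k$ are Presburger sets, and Presburger functions
  are piecewise affine. Given finitely many Presburger subsets of
  $S\times\Gamma$, there is a finite Presburger partition of $S$ over each piece
  of which they are finite disjoint unions of bands.
\end{fact}

\begin{fact}[\cite{DH}, Theorem 5.3, with \cite{CD}, Theorem B]\label{fa:prep}
  Given finitely many definable functions $f:K\to K$, there is a partition of
  $K$ into finitely many points and sets $c+\Lambda[S]$, with $S$ a Presburger
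  set, on each of which every $|f(t)|$ depends only on $|t-c|$. In particular
  there are a finite set $C$ and an integer $M$ such that $|f(t)|=|f(t')|$
  whenever $|t-t'|\leq|\pi^M(t-c)|$ for all $c\in C$.
\end{fact}

The dimension of a definable set $X$ is the largest $d$ such that some coordinate
projection of $X$ to $K^d$ has nonempty interior. We let
$\partial X=\overline X\setminus X$.

\begin{fact}[\cite{HM,CDL}]\label{fa:dim}
  Definable bijections preserve dimension, the dimension of a finite union is
  the maximum of the dimensions, and $\dim\partial X<\dim X$ for
  $X\neq\emptyset$. Every definable function is continuous on each piece of a
  finite definable partition of its domain.
\end{fact}

By a {\em space} we mean a disjoint union of definable subsets of various $K^j$,
indexed by a finite set of {\em labels}, together with a definable ultrametric
$\dist$ with values in $|K|$ which on each of these subsets is induced by
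$\|\cdot\|$. A definable subset of $K^n$ is a space with one label. In a
definable family of spaces the set of labels is fixed. A space has {\em size
$\leq r$} if its diameter and the norms of all coordinates of all its points are
$\leq r$.

\section{Radial Lipschitz continuity}
\label{se:radial}

In this section we show that a definable family of Lipschitz maps $f_t$ between
spaces of size $\leq|t|$ is also Lipschitz in $t$, with the same constant, if one
leaves out finitely many values of $|t|$ (Proposition~\ref{pr:radial}). It is
crucial for isometries that the constant does not increase, however small $p$ is.

An element $x\neq0$ of an elementary extension of $K$ is {\em radial} if
$v(x)\notin\Gamma$. For any $x$ let $K\langle x\rangle$ be the set of all $f(x)$
with $f$ definable over $K$. Thanks to Skolem functions it is an elementary
extension of $K$. An element $t$ is {\em infinitesimal} if $v(t)>k$ for every
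$k\in\NN$, and we write $a\sim b$ if $a=b(1+t)$ with $t$ infinitesimal.

If $x$ is radial then the value group of $K\langle x\rangle$ is not $\ZZ$. Hence
{\em overspill} holds there: a Presburger set which has no element greater than
all the integers is bounded above by an integer. Indeed it is bounded above, so
it is empty or has a maximum.

\begin{lemma}\label{le:radial}
  Let $x$ be radial and $L=K\langle x\rangle$.
  \begin{enumerate}
    \item Every formula over $K$ satisfied by $x$ holds on some set
      $\Lambda[S]$, defined over $K$, which contains $x$.
    \item Every element of $v(L^*)$ is $h(v(x))$ for some Presburger function
      $h$ over $K$.
    \item For every infinitesimal $t\in L$ there is a unique elementary
      embedding $\sigma_t:L\to L$ over $K$ with $\sigma_t(x)=x(1+t)$. It
      satisfies $\sigma_t(u)\sim u$ for all $u\in L$.
  \end{enumerate}
\end{lemma}

\begin{proof}
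Apply Fact~\ref{fa:prep} to a function $f$ definable over $K$, and let
$c+\Lambda'[S']$ be the piece containing $x$, with $\Lambda'$ a coset of $Q_M$.
As $x$ is radial, $c/x$ or $x/c$ is infinitesimal. Where $|c|\leq|\pi^Ms|$, the
elements $s$ and $s-c$ have the same norm and the same class modulo $Q_M$. Where
$|s|\leq|\pi^Mc|$, so do $-c$ and $s-c$. In both cases $x$ lies in a set
$\Lambda[S]$ on which $|f(s)|$ depends only on $v(s)$. This gives (2) by
Fact~\ref{fa:pres}, and (1) by taking for $f$ an indicator function.

The element $x(1+t)$ lies in every $\Lambda[S]$ which contains $x$. So it has the
same type as $x$ over $K$, which gives $\sigma_t$, and $|f(x(1+t))|=|f(x)|$ for
every $f$. Thus $\sigma_t$ preserves norms. It also preserves each coset of each
$Q_M$, whence $\sigma_t(u)\sim u$.
\end{proof}

\begin{lemma}\label{le:spherical}
  $K$ has an elementary extension which is spherically complete, that is in
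  which every chain of balls has nonempty intersection.
\end{lemma}

\begin{proof}
The cardinality of a valued field is bounded in terms of its value group and
residue field. So, taking unions of elementary chains, we may assume that every
proper elementary extension of $K$ has a larger value group. Suppose that a chain
of balls of $K$ has empty intersection, and take $x$ in an elementary extension
lying in all of them. Each $c\in K$ is outside one of these balls, hence
$v(x-c)\in\Gamma$. Given a definable $f$, the piece $c+\Lambda[S]$ of
Fact~\ref{fa:prep} which contains $x$ therefore contains some $s\in K$ with
$|s-c|=|x-c|$, and $|f(x)|=|f(s)|$. So $K\langle x\rangle$ has value group
$\Gamma$, a contradiction.
\end{proof}

\begin{lemma}\label{le:displacement}
  Let $x$ be radial and $u\in L=K\langle x\rangle$.
  \begin{enumerate}
    \item There is $k\in\NN$ such that $|\sigma_t(u)-u|\leq|\pi^{-k}tu|$ for
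      every infinitesimal $t\in L$.
    \item If $K$ is spherically complete and $|u|\leq|x|$, then
      $|\sigma_t(u)-u|\leq|tx|$ for every infinitesimal $t\in L$.
  \end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume that $u=f(x)\neq0$, with $f$ definable over $K$. For $t\in L^*$
let
\[
  g(t)=\frac{f(x(1+t))-f(x)}{t\,f(x)}.
\]
Let $t\neq0$ be infinitesimal. Then $tg(t)=(\sigma_t(u)-u)/u$ is infinitesimal.
For every $w\in L$ and every integer $j\geq1$, Lemma~\ref{le:radial} gives
\[
  \sigma_t^j(w)-w=\sum_{i<j}\sigma_t^i\big(\sigma_t(w)-w\big)
  \sim j\big(\sigma_t(w)-w\big).
\]
With $w=x$ we see that $\sigma_t^j=\sigma_{t_j}$ for some $t_j\sim jt$. With $w=u$
we then get $|g(t_j)|=|g(t)|$.

Let $C\subseteq L$ and $M$ be given by Fact~\ref{fa:prep} for $g$, in $L$. For
each $c\in C$ there is at most one $j$ with $jt\sim c$, and for the other $j$ we
have $|t_j-jt|\leq|\pi^M(jt-c)|$. Hence $|g(jt)|=|g(t_j)|=|g(t)|$ for all large
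$j$. Applying this to $pt$ and to $t$ we obtain $|g(pt)|=|g(jpt)|=|g(t)|$ for
large $j$.

By overspill there is $k_0\in\NN$ such that $|g(pt)|=|g(t)|$ and $|tg(t)|\leq1$
for every $t\in L^*$ with $v(t)\geq k_0$. Let $k=k_0+v(p)$. We claim that
$|g(t)|\leq|\pi|^{-k}$ for all these $t$. Otherwise there is a counterexample $t$
of least valuation. Since $|g(t)|\leq|t|^{-1}$ we have $v(t)>k$, and then $t/p$ is
a counterexample too, which is absurd.

(2) The valuation rings of $K$ and $L$ have the same finite quotient modulo each
$\pi^j$. By spherical completeness there is thus $m\in R$ such that $u/x-m$ is
infinitesimal. Let $u'=u-mx$. By (1), for some $k\in\NN$ we have
$|\sigma_t(u')-u'|\leq|\pi^{-k}tu'|\leq|tx|$. As $\sigma_t(mx)-mx=mtx$, the result
follows.
\end{proof}

\begin{proposition}\label{pr:radial}
  Let $(A_\gamma)_{\gamma\in S}$ and $(A'_\gamma)_{\gamma\in S}$ be definable
  families of spaces of size $\leq|\pi|^\gamma$, with $S\subseteq\Gamma$. Let
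  $\kappa\geq1$ and let $f_t:A_{v(t)}\to A'_{v(t)}$, for $t\in\Lambda[S]$, be a
  definable family of $\kappa$-Lipschitz maps. Then there are an integer
  $M\geq1$ and a finite set $F\subseteq\Gamma$ such that
  \begin{equation}\label{eq:radial}
    \dist\big(f_t(w),f_{t'}(w)\big)\leq\kappa|t-t'|
  \end{equation}
  for all $t,t'\in\Lambda[S\setminus F]$ with $|t-t'|\leq|\pi^Mt|$ and all
  $w\in A_{v(t)}$.
\end{proposition}

\begin{proof}
Let $T_M$ be the set of $t\in\Lambda[S]$ such that (\ref{eq:radial}) fails for some
$w$ and some $t'\in\Lambda[S]$ with $|t-t'|\leq|\pi^Mt|$. These definable sets
decrease with $M$, and we must show that some $v(T_M)$ is finite. By
Lemma~\ref{le:spherical} we may assume that $K$ is spherically complete.

If every $v(T_M)$ is infinite, the Compactness Theorem gives a radial $x$ lying in
every $T_M$. By overspill in $L=K\langle x\rangle$, the inequality
(\ref{eq:radial}) fails for a triple $(x,x',w)$ in $L$ with $x'=x(1+\varepsilon)$
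and $\varepsilon$ infinitesimal. Let $\sigma=\sigma_\varepsilon$. Since
$v(x')=v(x)$, it maps each of the spaces $A_{v(x)}$ and $A'_{v(x)}$ into itself.
It preserves labels, so by Lemma~\ref{le:displacement}(2) it moves every point of
these spaces by at most $|x-x'|$. Moreover $\sigma(f_x(w))=f_{x'}(\sigma w)$,
because $\sigma$ is elementary. Hence
\begin{align*}
  \dist\big(f_x(w),f_{x'}(w)\big)
  &\leq\max\Big(\dist\big(f_x(w),\sigma(f_x(w))\big),\
     \dist\big(f_{x'}(\sigma w),f_{x'}(w)\big)\Big)\\
  &\leq\kappa|x-x'|,
\end{align*}
contrary to the choice of $(x,x',w)$.
\end{proof}

\section{Conic complexes}
\label{se:complexes}

A {\em (conic) complex over} a Presburger set $S\subseteq\Gamma^k$ is a family of
spaces $Y=(Y_s)_{s\in S}$ obtained by finitely many applications of the following
rules.
\begin{description}
  \item[Point.] The constant families $\emptyset$ and $K^0$ are complexes over
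    $S$.
  \item[Cases.] If $S$ is the disjoint union of two Presburger sets, a complex
    over each of them gives a complex over $S$.
  \item[Join.] Let $Y'$, $Y''$ be complexes over $S$ and $\eta:S\to\Gamma$ a
    Presburger function such that $Y'_s$ and $Y''_s$ have diameter
    $\leq|\pi|^{\eta(s)}$. Their join is $Y'_s\sqcup Y''_s$, each point of $Y'_s$
    being at distance $|\pi|^{\eta(s)}$ from each point of $Y''_s$.
  \item[Cone.] Let $\Lambda$ be a coset and $Z$ a complex over $S\times\Gamma$
    such that $Z_{s,\gamma}$ has size $\leq|\pi|^\gamma$. Let $W$ be a complex
    over $S$ such that $\diam W_s\leq|\pi|^\gamma$ whenever
    $Z_{s,\gamma}\neq\emptyset$. The cone with {\em core} $W$ is
    \[
      Y_s=W_s\sqcup\bigsqcup_{\gamma\in\Gamma}\Lambda[\gamma]\times Z_{s,\gamma}.
    \]
    The {\em layer} $\Lambda[\gamma]\times Z_{s,\gamma}$ of {\em index} $\gamma$
    carries, as all our products do, the maximum of the two distances. Its points
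    are at distance $|\pi|^\gamma$ from those of $W_s$ and from those of the
    layers of larger index.
\end{description}

Each occurrence of $K^0$ in the construction gives a label, and the points of $Y_s$
with a given label form a {\em cell}. It has the form
\[
  \big\{x\in\Lambda_1\times\cdots\times\Lambda_j :
     (s,v(x_1),\dots,v(x_j))\in P\big\}
\]
with $P$ a Presburger set, so it is open in $K^j$. The condition on the size of
$Z_{s,\gamma}$ ensures that the distance on a cell is induced by $\|\cdot\|$. Thus
$Y$ is a semi-algebraic family of spaces. When $S$ is not mentioned it is a point.
For a complex $Z$ over $\Gamma$, we write $\Cone(\Lambda,Z)$ for the cone with
empty core.

\begin{remark}\label{re:complex}
  Complexes can be pulled back along Presburger maps $S'\to S$. By applying the
  rule of cases to the occurrences of $K^0$, one can split the cells according to
  any Presburger condition on $s$ and the valuations of the coordinates. A union
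  of cells is again a complex, which we call a {\em subcomplex}.

  A complex in an elementary extension of $K$ involves a finite tuple $s_0$ of
  parameters from the value group, and the requirements in the above rules are
  definable conditions on $s_0$. So it is the fiber at $s_0$ of a complex over
  some Presburger set, both defined over $K$.
\end{remark}

\begin{lemma}\label{le:balls}
  Let $Y$ be a complex over $S$, let $\rho$ be a Presburger function such that
  $Y_s$ has size $\leq|\pi|^{\rho(s)}$, and let $k\in\NN$. There are finitely many
  complexes $Y^i$ over $S$, each cell of which is contained in a cell of $Y$, such
  that for every $s$ the nonempty $Y^i_s$ are the distinct balls of radius
  $r=|\pi|^{\rho(s)+k}$ of $Y_s$.
\end{lemma}

\begin{proof}
We use induction on the construction of $Y$. Only joins and cones need attention,
and we may distinguish Presburger cases on $s$. A join with $\eta(s)\geq\rho(s)+k$
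is empty or a single ball. Otherwise its balls are those of its two parts.

Consider a cone, with $\Lambda$ a coset of $Q_M$. Its nonempty layers have index
$\geq\rho(s)$. If one of the layers of index $\geq\rho(s)+k$ is nonempty, these
layers and $W_s$ form a single ball, which is a subcomplex. If not, the balls
meeting $W_s$ are those of $W_s$. Every other ball lies in a layer of index
$\gamma=\rho(s)+j$ with $0\leq j<k$. It is the product of $\Lambda'[\gamma]$, for a
coset $\Lambda'\subseteq\Lambda$ of $Q_{\max(M,k-j)}$, and of a ball of radius
$|\pi|^{\gamma+k-j}$ of $Z_{s,\gamma}$. By the induction hypothesis for $Z$, these
products are cones with one layer and empty core.
\end{proof}

\begin{lemma}\label{le:fibers}
  Let $\Cone(\Lambda,Z)$ and $\Cone(\Lambda,Z')$ be two cones, let $\kappa\geq1$,
  and let $f_t:Z_{v(t)}\to Z'_{v(t)}$, for $t\in\Lambda$, be a definable family of
  $\kappa$-bi-Lipschitz bijections. Then there is a definable map
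  $\tau:\Lambda\to\Lambda$, preserving valuations, such that
  $(x,w)\mapsto(x,f_{\tau(x)}(w))$ is a $\kappa$-bi-Lipschitz bijection between the
  two cones.
\end{lemma}

\begin{proof}
Take $M$ and $F$ as in Proposition~\ref{pr:radial} for both $(f_t)$ and
$(f_t^{-1})$, with $M$ so large that $\Lambda$ contains a coset $\Lambda'$ of $Q_M$.
For $\gamma\in F$ let $\tau$ be constant on $\Lambda[\gamma]$. Elsewhere let
$\tau(x)=ux$, where $u$ is a unit depending only on $xQ_M$ and such that
$ux\in\Lambda'$. If $x,x'\in\Lambda[\gamma]$ then
$|\tau(x)-\tau(x')|\leq\min(|x-x'|,|\pi^Mx|)$, hence
\[
  \dist\big(f_{\tau(x)}(w),f_{\tau(x')}(w')\big)
  \leq\kappa\max\big(|x-x'|,\dist(w,w')\big).
\]
The same holds for the inverse maps, and distances between different layers are
unchanged.
\end{proof}

\section{Normal form}
\label{se:normal}

Let $A\subseteq K^n$ and $\chi:A\to\Gamma^l$ be definable. A {\em presentation} of
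$(A,\chi)$ is a complex $Y$ with a definable isometry $\varphi:Y\to A$ and a
semi-algebraic isometry $\psi:Y\to A$, such that on each cell $\chi\circ\varphi$
depends only on the valuations of the coordinates. By Fact~\ref{fa:pres} it is then
a Presburger function of these valuations.

\begin{theorem}[Normal form]\label{th:normal}
  Let $B$ be a ball of radius $r$ in $K^n$, or let $B=K^n$ and $r=\infty$. For every
  definable $\chi:K^n\to\Gamma^l$, the pair $(B,\chi)$ has a presentation of size
  $\leq r$.
\end{theorem}

The proof is by induction on $n$, for all $p$-optimal fields at once. The case $n=0$
is trivial. We let $n\geq1$, assume the theorem for $n-1$, and first describe the
spheres around a given point.

\begin{lemma}\label{le:conic}
  Let $\chi:K^n\to\Gamma^l$ be definable and $c\in K^n$. There is a finite set
  $F\subseteq\Gamma$ such that, for every large enough $M$, the set
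  $\{z: v(z-c)\in\Gamma\setminus F\}$ equipped with $\chi$ has a presentation of the
  form $\Cone(Q_M,Z)$, in which $\varphi$ and $\psi$ map the layer of index
  $\gamma\notin F$ onto the sphere $\{z:v(z-c)=\gamma\}$.
\end{lemma}

\begin{proof}
We may assume that $c=0$. For $i\leq n$ and $t\in K^*$ consider the slice
\[
  D^i_t=\{z\in K^n : z_i=t\mbox{ and }\|z\|=|t|\},
\]
which we identify with a ball of radius $|t|$ in $K^{n-1}$.

Let $x$ be radial. By the theorem for $n-1$ in $K\langle x\rangle$, the pair
$(D^i_x,\chi)$ has a presentation of size $\leq|x|$. By Remark~\ref{re:complex} and
Lemma~\ref{le:radial}(2), its complex is $Y_{v(x)}$ for a complex $Y$ over a subset
of $\Gamma$, defined over $K$. Its definable isometry is the member $\varphi_x$ of a
family $(\varphi_t)$ definable over $K$. On each cell, $\chi\circ\varphi_x$ is a
Presburger function $H$, defined over $K$, of $v(x)$ and the valuations of the
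coordinates. Its semi-algebraic isometry is an instance of some ring formula. That
some instance of this formula defines an isometry $Y_{v(t)}\to D^i_t$ is a
semi-algebraic condition on $t$. Where it holds, the Skolem functions of the pure
field provide a semi-algebraic family $(\psi_t)$ of such isometries. By
Lemma~\ref{le:radial}(1) there is a set $\Lambda[S]$ containing $x$ such that, for
all $t$ in it, $(Y_{v(t)},\varphi_t,\psi_t)$ is a presentation of $(D^i_t,\chi)$ of
size $\leq|t|$, with the same functions $H$.

By the Compactness Theorem, for each $i$ finitely many of these sets $\Lambda[S]$
cover all $t\in K^*$ whose valuation is outside a finite set $F$. Apply
Proposition~\ref{pr:radial} with $\kappa=1$ to the finitely many families
$(\varphi_t)$ and $(\psi_t)$, viewed as maps to $B(0,|t|)\subseteq K^n$, and enlarge
$F$ accordingly. Let $M$ be large. By the rule of cases we get, for each $i$ and each
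coset $\Lambda$ of $Q_M$, a complex $Y^{i,\Lambda}$ over $\Gamma\setminus F$ and
families of isometries $\varphi^i_t,\psi^i_t:Y^{i,\Lambda}_{v(t)}\to D^i_t$, for
$t\in\Lambda[\Gamma\setminus F]$. For $t,t'\in\Lambda[\gamma]$ they satisfy
$\|\varphi^i_t(w)-\varphi^i_{t'}(w)\|\leq|t-t'|$. As the $i$-th coordinate of
$\varphi^i_t(w)$ is $t$, the ultrametric inequality yields
\begin{equation}\label{eq:product}
  \big\|\varphi^i_t(w)-\varphi^i_{t'}(w')\big\|=\max\big(|t-t'|,\dist(w,w')\big).
\end{equation}
The same holds for $\psi$.

Let $E$ be a set of representatives modulo $\pi^M$ of the vectors of norm $1$ in
$K^n$. For $e\in E$ and $x\in Q_M[\gamma]$, the ball $B_{e,\gamma}=B(xe,|\pi^Mx|)$
does not depend on $x$. These balls partition the sphere of valuation $\gamma$, and
the distance from $B_{e,\gamma}$ to $B_{e',\gamma}$ is $|\pi|^\gamma\|e-e'\|$.

Given $e$, choose $i$ such that $e_i$ is a unit and let $\Lambda=e_iQ_M$. Let
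$\gamma\notin F$. The slices $D^i_{e_ix}$ with $x\in Q_M[\gamma]$ cover
$B_{e,\gamma}$. The inverse image $Z^e_\gamma$ of $B_{e,\gamma}$ under
$\varphi^i_{e_ix}$ is a ball of radius $|\pi|^{\gamma+M}$ of $Y^{i,\Lambda}_\gamma$.
By (\ref{eq:product}) it does not depend on $x$, and
\[
  \varphi:Q_M[\gamma]\times Z^e_\gamma\to B_{e,\gamma},\qquad
  (x,w)\mapsto\varphi^i_{e_ix}(w)
\]
is an isometry. Which of the balls listed by Lemma~\ref{le:balls} is $Z^e_\gamma$
depends definably on $\gamma$. So $Z^e$ is a complex over $\Gamma\setminus F$, by
Fact~\ref{fa:pres} and the rule of cases.

Similarly $(x,w)\mapsto\psi^i_{e_ix}(w)$ is an isometry from
$Q_M[\gamma]\times Z^e_\gamma$ onto some $B_{e',\gamma}$, where $e'\in E$ is a
Presburger function of $\gamma$. We define $\psi$ by composing it with an element of
${\rm GL}_n(R)$, chosen once for each pair $(e,e')$, which maps $e'$ to $e$.

Finally let $Z_\gamma=\emptyset$ for $\gamma\in F$. For the other $\gamma$ let
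$Z_\gamma$ be the disjoint union of the $Z^e_\gamma$, with distance
$|\pi|^\gamma\|e-e'\|$ between $Z^e_\gamma$ and $Z^{e'}_\gamma$. As $E$ is a finite
ultrametric space this is an iterated join, and it has size $\leq|\pi|^\gamma$. The
maps $\varphi$ and $\psi$ are isometries from each layer onto the corresponding
sphere, hence on the whole cone. On each cell $\chi\circ\varphi$ is given by one of
the functions $H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:normal}]
By Remark~\ref{re:complex}, a presentation of size $\leq r$ in an elementary
extension is given by parameters subject to a first-order condition over $K$, so it
yields one in $K$. We may therefore assume that $K$, and hence $K^n$, is spherically
complete. Call a ball, or $K^n$ itself, {\em good} if the conclusion holds for it and
{\em bad} otherwise.

Given $c\in K^n$, take $F$ as in Lemma~\ref{le:conic}. For $\gamma\in F$ the sphere
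$v(z-c)=\gamma$ is a finite union of balls of radius $|\pi|^{\gamma+1}$. Let $\cB_c$
be the finite set of all these balls. None of them contains $c$. We claim that {\em if
$c\in B$ and all the members of $\cB_c$ contained in $B$ are good, then $B$ is good}.

We argue by induction on the number of $\gamma\in F$ with $|\pi|^\gamma\leq r$, where
$r$ is the radius of $B$. If there is none, $B$ is presented by the layers of
Lemma~\ref{le:conic} which map into $B$, with a one-point core sent to $c$. Otherwise
let $\gamma$ be the least one. The ball $B(c,|\pi|^{\gamma+1})$ is good by induction.
Then $B'=B(c,|\pi|^\gamma)$ is good, by an iterated join of this ball and of members of
$\cB_c$. Now $B$ is presented by the cone whose core presents $B'$ and whose layers are
those of Lemma~\ref{le:conic} which map into $B\setminus B'$. This proves the claim.

Suppose that some ball is bad. Take a maximal chain $\cC$ of bad balls and a point $c$
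in its intersection. By the claim each member of $\cC$ contains a bad member of $\cB_c$.
Since $\cB_c$ is finite, some bad $B'\in\cB_c$ is contained in all the members of $\cC$.
By maximality $B'\in\cC$, which is absurd because $c\notin B'$. So every ball is good,
and by the claim so is $K^n$.
\end{proof}

Taking for $\chi$ the indicator function of $X$ and splitting the cells, we get
Theorem~\ref{th:intro-normal}. More generally, the bijection in Corollary~5.5 of
\cite{DH} can be replaced by an isometry of the ambient space.

\begin{corollary}\label{co:semialg}
  Let $X\subseteq K^n$ and $\theta_1,\dots,\theta_k:K^n\to K$ be definable, and let
  $m\geq1$. There are a definable isometry $h$ of $K^n$ and semi-algebraic functions
  $\tilde\theta_j$ such that $h^{-1}(X)$ is semi-algebraic and
  $\theta_j(h(z))\in(1+\pi^mR)\tilde\theta_j(z)$ for all $z$ and $j$. If $K=\QQ_p$, then
  $h^{-1}(X)$ can be taken to be defined by a ring formula without parameters.
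\end{corollary}

\begin{proof}
Let $\chi$ encode membership in $X$ and, for each $\theta_j$, whether it vanishes and
otherwise its valuation and its class modulo $Q_m$. Take a presentation of $(K^n,\chi)$
and let $h=\varphi\circ\psi^{-1}$. Then $\chi\circ h$ is semi-algebraic, and
semi-algebraic Skolem functions give the $\tilde\theta_j$. Over $\QQ_p$, with $\pi=p$, the
complex and $\chi\circ\varphi$ need no parameters. By \cite{Dri} we can then choose $\psi$
without parameters as well.
\end{proof}

The Triangulation Theorem of \cite{Dar} says that every semi-algebraic set over a
$p$-adically closed field is semi-algebraically homeomorphic to the union of a $p$-adic
simplicial complex, as defined there. Hence:

\begin{corollary}\label{co:triang}
  Every definable set in a $p$-optimal field is definably homeomorphic to the union of a
  $p$-adic simplicial complex.
\end{corollary}

In a family, the definable isometry type depends only on finitely many valuations:

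\begin{corollary}[Isometric triviality]\label{co:family}
  Let $(X_a)_{a\in A}$ be a definable family of subsets of $K^n$. There are a complex $Y$
  over some $S$, a union $Y^\circ$ of cells of $Y$, a definable map $s:A\to S$ and a
  definable family of isometries $\varphi_a:Y_{s(a)}\to K^n$ such that
  $\varphi_a(Y^\circ_{s(a)})=X_a$ for all $a\in A$.
\end{corollary}

\begin{proof}
Theorem~\ref{th:intro-normal} applies to $X_a$ for every $a$ in every elementary
extension. By Remark~\ref{re:complex} and the Compactness Theorem, finitely many pairs
$(Y,Y^\circ)$ and finitely many formulas for $\varphi_a$ suffice for all $a$. Skolem
functions choose the parameters. We make the bases of these complexes disjoint subsets of
the same $\Gamma^k$ and combine them by the rule of cases.
\end{proof}

\section{Classification up to isometry}
\label{se:class}

In this section $K$ is a finite extension of $\QQ_p$, so $\Gamma=\ZZ$. For a space $Y$ of
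diameter $\leq|\pi|^\gamma$, let $T(Y,\gamma)$ be the tree whose nodes at depth
$\lambda\geq0$ are the balls of radius $|\pi|^{\gamma+\lambda}$ of $Y$. For
$X\subseteq R^n$ let $T(X)=T(X,0)$. Products of trees are taken depth by depth. To
{\em attach} a tree to a node is to identify its root with that node.

We recall the definition from Section~4.1 of \cite{Hal10}, with $R$ in place of $\ZZ_p$.
It concerns families of trees indexed by a Presburger set $S$, up to isomorphism.
\begin{itemize}
  \item A family is {\em of level $0$} if it is obtained from a fixed finite tree, possibly
    empty, by replacing each edge by a path whose length is a positive affine function of
    $s$. An edge ending in a leaf may also be replaced by an infinite path. The original
    nodes are the {\em joints} and the paths are the {\em bones}.
  \item A {\em side branch of level $d$} consists of a fixed nonempty finite tree, to each
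    leaf $w$ of which is attached $T(R)\times T^w_s$, where $T^w$ is a family of nonempty
    trees of level $d$.
  \item A family {\em of level $d+1$} is obtained from a family of level $0$ (its
    {\em skeleton}), in which the lengths of the bones are constant modulo some $N$, by
    attaching a side branch of level $d$ to every node. At a joint this side branch is
    parametrized by $s$. At the node of depth $\lambda$ inside a bone it is parametrized by
    $(s,\lambda)$, and its data depend only on the bone and on $\lambda$ modulo $N$.
\end{itemize}
The one-node tree is of every level, so a side branch may be {\em trivial}, that is reduced
to its root.

\begin{theorem}\label{th:trees}
  If $X\subseteq R^n$ is definable of dimension $\leq d$, then $T(X)$ is of level $d$.
\end{theorem}

\begin{proof}
Call a side branch {\em proper} if its finite tree has more than one node. Finitely many
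proper side branches attached to the same node merge into a single one. Say that a family of
trees is {\em of type $d$} if, on each piece of a finite Presburger partition of $S$, it is of
level $d$ with only proper or trivial side branches on its skeleton. This property is
preserved when we identify the roots of two families, or attach a family to the end of a path
whose length is a Presburger function. Indeed it suffices to take a common modulus $N$ and to
refine the partition.

By Theorem~\ref{th:intro-normal}, $X$ is isometric to a complex whose nonempty cells have
dimension $\leq d$. So it is enough to prove the following. {\em If $Y$ is a complex over $S$
with $\dim Y_s\leq d$, and $\rho$ is a Presburger function with
$\diam Y_s\leq|\pi|^{\rho(s)}$, then $T(Y_s,\rho(s))$ is of type $d$.} We use induction on
$d$, and for fixed $d$ on the construction of $Y$, partitioning $S$ whenever needed.

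Points and cases are clear. For a join we may assume that both parts are nonempty. The tree is
then a path of length $\eta(s)-\rho(s)$, with $T(Y'_s,\eta(s))$ and $T(Y''_s,\eta(s))$ attached
to its end.

Let $Y$ be a cone, with $\Lambda$ a coset of $Q_M$. We may assume that each $Y_s$ has a nonempty
layer, since otherwise $Y_s=W_s$. Then $d\geq1$ and $\dim Z_{s,\gamma}\leq d-1$. Consider a
nonempty layer $L_{s,\gamma}$, and $j\in\{0,\dots,M\}$ such that
$\diam L_{s,\gamma}\leq|\pi|^{\gamma+j}$. The balls of radius $|\pi|^{\gamma+M+1}$ of
$L_{s,\gamma}$ are the products of a maximal proper sub-ball of $\Lambda[\gamma]$ with one of the
balls $Z^i_{s,\gamma}$ given by Lemma~\ref{le:balls}. The tree of such a product is
\[
  T(R)\times T(Z^i_{s,\gamma},\gamma+M+1),
\]
and the second factor is of type $d-1$. Up to depth $M+1-j\geq1$, the tree
$T(L_{s,\gamma},\gamma+j)$ has bounded size and depends definably on $(s,\gamma)$. Hence, on each
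piece of a finite Presburger partition of the set of these $(s,\gamma)$, the tree
$T(L_{s,\gamma},\gamma+j)$ is a proper side branch of level $d-1$.

Let $\alpha(s)\in\ZZ$ and $\beta(s)\in\ZZ\cup\{\infty\}$ be the infimum and the supremum of the
indices of the nonempty layers. If $\rho(s)>\alpha(s)$, then $Y_s$ is a single layer and
$\rho(s)=\alpha(s)+j$ with $j\leq M$. In this case the tree is one of the above side branches,
attached to a one-node skeleton.

Otherwise the tree is a path, with nodes indexed by the integers $\gamma$ from $\rho(s)$ to
$\beta(s)$, and with $T(L_{s,\gamma},\gamma)$ attached to the node $\gamma$ whenever this layer is
nonempty. If $\beta(s)$ is finite and $W_s\neq\emptyset$, the tree $T(W_s,\beta(s))$, which is of
type $d$, is also attached to the last node. If $\beta(s)=\infty$ then $W_s$ has at most one point
and adds no node. By Fact~\ref{fa:pres}, after partitioning $S$, finitely many affine functions of
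$s$ cut the path into intervals on which the piece containing $(s,\gamma)$, or the emptiness of the
layer, depends only on $\gamma$ modulo some $N$. We put joints at the cut points and at the ends of
the path. We then partition $S$ again, so that these points are affine in $s$, in a constant order
and constant modulo $N$, and so that the side branch at each joint has fixed data. Substituting
$\gamma=\rho(s)+\lambda$ gives a family of type $d$.
\end{proof}

We now turn to the definability of isometries, which rests on a cancellation property.

\begin{lemma}\label{le:cancel}
  Let $D$ be a ball of $K$, and let $Z\subseteq K^n$ and $Z'\subseteq K^{n'}$ be bounded definable
  sets. If $D\times Z$ and $D\times Z'$ are isometric then so are $Z$ and $Z'$.
\end{lemma}

\begin{proof}
Let $F_j$ be the closure of $\partial^jZ$. These sets decrease, they are eventually empty by
Fact~\ref{fa:dim}, and $Z=F_0\setminus(F_1\setminus(F_2\setminus\cdots))$. Define $F'_j$ likewise. An
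isometry $D\times Z\to D\times Z'$ extends to the closures, and then maps each $D\times F_j$ onto
$D\times F'_j$.

Choose $\gamma$ such that all these sets have diameter $\leq|\pi|^\gamma$. Color each node of
$T=T(F_0,\gamma)$ by the largest $j$ such that it meets $F_j$, and similarly for $T'=T(F'_0,\gamma)$.
We have an isomorphism of colored trees $H\times T\cong H\times T'$, where $H=T(D,\gamma)$ is a tree in
which the number of children of a node is positive and depends only on its depth.

We claim that for every such $H$, the truncation of $H\times T$ at depth $k$ determines that of $T$ up
to isomorphism. The two roots have the same color. Let $T_i$ be the subtrees at the children of the root
of $T$, and let the root of $H$ have $b$ children, each with subtree $H'$. The subtrees at the children
of the root of $H\times T$ are the $H'\times T_i$, each taken $b$ times. So the claim follows by
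induction on $k$.

By K\"onig's lemma the colored trees $T$ and $T'$ are isomorphic. This gives an isometry $F_0\to F'_0$
which maps each closed set $F_j$ onto $F'_j$, hence $Z$ onto $Z'$.
\end{proof}

\begin{theorem}\label{th:rigid}
  Let $(X_a)_{a\in A}$ and $(X'_a)_{a\in A}$ be definable families of subsets of $K^n$ and $K^{n'}$. There
  is a definable family of maps which contains an isometry $X_a\to X'_a$ for every $a$ such that $X_a$ and
  $X'_a$ are isometric. In particular the set of these $a$ is definable.
\end{theorem}

\begin{proof}
We use induction on a bound $d$ for the dimensions of all the $X_a$ and $X'_a$. In an ultrapower
$\tilde K$ of $(K,\cL)$, call a map {\em internal} if it is an ultraproduct of arbitrary maps. It suffices
to prove:
\begin{itemize}
  \item[$(*)$] In every ultrapower $\tilde K$, if there is an internal isometry $f:X\to X'$ between definable
    sets of dimension $\leq d$, then there is a definable one.
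\end{itemize}
Indeed, suppose that the theorem fails. For each finite set $\Phi$ of formulas there is then $a_\Phi$ whose
two fibers are isometric, but not by an instance of a formula in $\Phi$. An ultrafilter containing
$\{\Phi:\theta\in\Phi\}$ for each formula $\theta$ gives a counterexample to $(*)$.

For $d=0$ the sets are finite and $(*)$ is trivial. Let $d\geq1$. By {\L}o\'s's theorem,
Lemma~\ref{le:cancel} and the induction hypothesis hold in $\tilde K$, with ``isometric'' read as
``internally isometric''. Moreover $f$ extends to an internal isometry $\overline X\to\overline{X'}$.

Identify $X$ with a complex, by Theorem~\ref{th:intro-normal} in $\tilde K$. Unfolding the joins and the cores,
we write it as a finite disjoint union of points and of nonempty cones $\Cone(\Lambda,Z)$. Let $M_0$ be an upper
bound for the integers $M$ attached to these cosets $\Lambda$. Form a finite set $C\subseteq\overline X$ which
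contains these points, and one more point for each cone. This is a point of the nonempty layer of largest index
if there is one. Otherwise it is the limit of the layers as $\gamma\to\infty$, which exists by transfer from the
complete field $K$.

A point $y$ in a layer of index $\gamma$ is at distance $\leq|\pi|^\gamma$ from $C$. So if $B(y,r)$ misses $C$,
then $|\pi^{M_0}|r<\diam\Lambda[\gamma]$, while every point of $X$ outside this layer is at distance
$\geq\diam\Lambda[\gamma]$ from $y$. Therefore:
\begin{itemize}
  \item[$(**)$] If $y\in X$ and $B(y,r)\cap C=\emptyset$, then $X\cap B(y,|\pi^{M_0}|r)$ is definably isometric to
    the product of a ball of $\tilde K$ of radius $|\pi^{M_0}|r$ and a bounded definable subset of $X$ of
    dimension $<d$.
\end{itemize}
Enlarging $C$ and $M_0$, we may assume that $(**)$ also holds for $X'$ and $f(C)$.

Let $B$ be a ball meeting $X$, or the whole space. We show by induction on the cardinality of $B\cap C$ that there
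is a definable isometry from $X\cap B$ onto $f(X\cap B)$. Note that the latter set is the trace on $X'$ of a ball
of the same radius. Note also that such isometries on finitely many disjoint balls glue to an isometry, because the
distance between points of two disjoint balls is constant and is preserved by $f$.

If $B$ is a ball of radius $r$ which misses $C$, split it into finitely many balls of radius $|\pi^{M_0}|r$. On each
of those which meet $X$, the result follows from $(**)$ on both sides, Lemma~\ref{le:cancel}, and the induction
hypothesis on $d$.

Otherwise pick $c\in B\cap C$. Apply Lemma~\ref{le:conic} to the indicator function of $X$ at $c$, and to that of $X'$
at $f(c)$, with the same $M$ and $F$. Passing to subcomplexes, we identify the parts of $X\cap B$ and $f(X\cap B)$ which
lie on the spheres of index $\gamma\notin F$ with cones $\Cone(Q_M,Z)$ and $\Cone(Q_M,Z')$. The map $f$ sends each layer
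onto the layer of the same index. For $t\in Q_M[\gamma]$, the spaces $\{t\}\times Z_\gamma$ and $\{t\}\times Z'_\gamma$
are bounded definable subsets of $X$ and $X'$ of dimension $<d$. By Lemma~\ref{le:cancel} they are internally isometric.
The induction hypothesis on $d$ and Skolem functions give a definable family of isometries $Z_{v(t)}\to Z'_{v(t)}$. Then
Lemma~\ref{le:fibers}, with $\kappa=1$, gives a definable isometry between the two cones which preserves the indices.

Each of the finitely many remaining spheres in $B$ is a finite union of balls containing fewer points of $C$, to which
the inner induction applies. Finally we send $c$ to $f(c)$ if $c\in X$. The resulting bijection maps each sphere around
$c$ isometrically onto the sphere of the same radius around $f(c)$, so it is an isometry. Taking for $B$ the whole space
proves $(*)$.
\end{proof}

\begin{corollary}\label{co:class}
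  Let $K=\QQ_p$. Two closed definable sets $X\subseteq\ZZ_p^n$ and $X'\subseteq\ZZ_p^{n'}$ are definably isometric if and
  only if their trees are isomorphic. The trees of such sets of dimension $\leq d$ are exactly the trees of level $d$
  without leaves.
\end{corollary}

\begin{proof}
The points of a closed set are the infinite branches of its tree, so an isomorphism of trees gives an isometry, and
Theorem~\ref{th:rigid} applies. The trees are of level $d$ by Theorem~\ref{th:trees}. Conversely, by Theorem~1.2 of
\cite{Hal10}, every tree of level $d$ without leaves is the tree of a semi-algebraic set of dimension $\leq d$, hence
also of its closure.
\end{proof}

\section{Lipschitz triviality}
\label{se:lip}

Here $K$ is again an arbitrary $p$-optimal field. In view of Corollary~\ref{co:family} it remains to compare the fibers
of a complex. The difficulty is that the number of layers varies, and the next lemma allows us to absorb the extra ones.

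\begin{lemma}\label{le:absorb}
  Let $\Lambda$ be a coset of $Q_M$, and let $J$ be a progression with endpoints $\beta-\ell$ and $\beta$ in $\Gamma$,
  where $\ell\geq0$. There is a semi-algebraic $|\pi|^{-2(M+\ell)}$-bi-Lipschitz bijection $\Lambda[J]\to\Lambda[\beta]$.
\end{lemma}

\begin{proof}
After dividing by an element of $\Lambda[\beta]$ we have $\Lambda=Q_M$ and $\beta=0$, and $J$ is an interval of some
$N\Gamma$. Let $P=Q_M[N\Gamma]\cap R$ and pick $a\in P$ with $v(a)=\ell$. The set $\Lambda[J]$ is the disjoint union of
\[
  U_1=\Lambda[J\setminus\{0\}],\qquad U_2=1+\pi^MP,\qquad U_3=1+\pi^M(R\setminus P).
\]
Let $g(x)=1+\pi^Max$ on $U_1$, let $g(1+\pi^My)=1+\pi^May$ on $U_2$, and let $g$ be the identity on $U_3$. As
$aU_1=P\setminus aP$, this is a bijection onto $1+\pi^MR=\Lambda[0]$.

On the three pieces $g$ multiplies distances by $|\pi^Ma|$, $|a|$ and $1$ respectively. For $y\in P$ and
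$y'\in R\setminus P$ we have
\[
  |\pi^M|\max(|y|,|y'|)\leq|y-y'|\leq\max(|y|,|y'|),
\]
because $y(1+\pi^MR)\subseteq P$. So $g$ multiplies the distance from a point of $U_2$ to a point of $U_3$ by a factor
between $|\pi^Ma|$ and $|\pi|^{-M}$. The distance from a point of $U_1$ to a point of $U_2\cup U_3$ lies between $1$ and
$|a|^{-1}$, and that of their images between $|\pi^{2M}a|$ and $1$.
\end{proof}

For $s,s'\in\Gamma^k$ let $\delta(s,s')=1+\sum_i\max(s_i-s'_i,s'_i-s_i)\in\Gamma$.

\begin{proposition}\label{pr:move}
  Let $Y$ be a complex over $S$. There are a finite Presburger partition of $S$, an integer $m$ and a definable family of
  maps which contains, for all $s,s'$ in the same piece, a $|\pi|^{-m\delta(s,s')}$-bi-Lipschitz bijection $Y_s\to Y_{s'}$
  preserving the labels.
\end{proposition}

\begin{proof}
We use induction on the construction of $Y$. By the Compactness Theorem it suffices to find a partition such that, for all
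$s,s'$ in the same piece in any elementary extension, there is such a definable bijection for some $m$. Given $s$ and $s'$,
call an element of the value group {\em small} if it lies between $-m\delta(s,s')$ and $m\delta(s,s')$ for some $m\in\NN$.
Call a map {\em controlled} if it is a definable bijection which preserves labels and is $|\pi|^{-\epsilon}$-bi-Lipschitz for
some small $\epsilon$. The values at $s$ and $s'$ of an affine function have a small difference.

Points and cases are clear. For a join, refine the partitions given for its two parts so that $\eta$ is affine on each piece,
and take the union of two controlled maps.

Let $Y$ be a cone. The induction hypothesis gives partitions of $S$ for $W$ and of $S\times\Gamma$ for $Z$. By
Fact~\ref{fa:pres} we may assume that the first has one piece and that the second consists of bands over $S$. For
$J\subseteq\Gamma$ let $Y_s[J]$ be the union of the layers with index in $J$. Call a controlled map $Y_s[J]\to Y_{s'}[J']$
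{\em admissible} if it changes the indices by at most some small amount. The distance between two different layers is determined
by the smaller index, and the distance from a layer to the core by its index. So finitely many admissible maps with disjoint
sources and disjoint targets, together with a controlled map of the cores, glue to a controlled map. Thus it suffices to find an
admissible map $Y_s[I]\to Y_{s'}[I']$, where $I$ and $I'$ are the fibers of one band over $s$ and $s'$. We use two constructions.

(a) {\em If $J\subseteq I\cap I'$ is a progression, there is an admissible map $Y_s[J]\to Y_{s'}[J]$.} Indeed the induction
hypothesis and Skolem functions give a definable family of controlled maps $Z_{s,v(t)}\to Z_{s',v(t)}$, for $t\in\Lambda[J]$, with
a common constant. Lemma~\ref{le:fibers} applies.

(b) {\em If $J\subseteq I$ and $J'\subseteq I'$ are progressions and $J\cup J'$ lies in an interval of small length, there is an
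admissible map $Y_s[J]\to Y_{s'}[J']$.} Any controlled map will do. Let $\beta=\max J$ and $\beta'=\max J'$. For $\gamma\in J$ the
space $Z_{s,\beta}$ has size $\leq|\pi|^\gamma$, and the cone with this constant fiber over $J$ is the product
$\Lambda[J]\times Z_{s,\beta}$. As in (a), Lemma~\ref{le:fibers} gives a controlled map from $Y_s[J]$ onto this product.
Lemma~\ref{le:absorb} then gives one onto $\Lambda[\beta]\times Z_{s,\beta}$. In the same way $Y_{s'}[J']$ has a controlled map onto
$\Lambda[\beta']\times Z_{s',\beta'}$. We pass from one product to the other by a homothety on the first factor and by the induction
hypothesis on the second.

The corresponding endpoints of $I$ and $I'$ are both infinite or have a small difference. If $I$ has small length, (b) applies to $I$
and $I'$. Otherwise $I\cap I'$ is an infinite progression. Remove its least and its greatest element, when they exist, and apply (a) to
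the resulting progression $J$. On each side where the band is bounded, $I\setminus J$ and $I'\setminus J$ both leave a nonempty
progression, and (b) applies to these two.
\end{proof}

\begin{lemma}\label{le:continuous}
  Let $f:A\times K^n\to K^l$ be definable, with $A\subseteq K^m$, and assume that each $f(a,\cdot)$ is Lipschitz. Then $A$ has a finite
  definable partition such that the restriction of $f$ to $A_i\times K^n$ is continuous for each piece $A_i$.
\end{lemma}

\begin{proof}
Let $A'$ be the set of $a$ such that $f$ is discontinuous at some point $(a,z)$. By induction on the dimension it suffices to show that
$\dim A'<\dim A$ when $A\neq\emptyset$. For $a\in A'$ choose definably such a point $z(a)$, and $k(a)\in K^*$ such that $f(a,\cdot)$ is
$|k(a)|$-Lipschitz. If $\dim A'=\dim A$, Fact~\ref{fa:dim} gives $A''\subseteq A'$ of the same dimension on which $z(a)$, $k(a)$ and
$f(a,z(a))$ are continuous. For dimension reasons $A''$ is not contained in $\partial(A\setminus A'')$, so it is a neighbourhood in $A$ of
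some point $a$. For $a'\in A''$ we have
\[
  \|f(a',z')-f(a,z(a))\|\leq
  \max\big(|k(a')|\,\|z'-z(a')\|,\ \|f(a',z(a'))-f(a,z(a))\|\big).
\]
So $f$ is continuous at $(a,z(a))$, a contradiction.
\end{proof}

\begin{theorem}[Lipschitz triviality]\label{th:hardt}
  Let $A\subseteq K^m$ and $X\subseteq A\times K^n$ be definable. There is a finite definable partition of $A$ such that, for each piece
  $A_i$ and each $a_0\in A_i$, there is a definable homeomorphism $(a,z)\mapsto(a,h_a(z))$ of $A_i\times K^n$ in which every $h_a$ is
  bi-Lipschitz and maps $X_{a_0}$ onto $X_a$.
\end{theorem}

\begin{proof}
Take $Y$, $s$ and $(\varphi_a)$ as in Corollary~\ref{co:family}, and pull back by $s$ the partition of Proposition~\ref{pr:move}. Fix a point
$b$ in one piece. For $a$ in this piece, choose definably a bi-Lipschitz bijection $g_a:Y_{s(b)}\to Y_{s(a)}$ which preserves the labels. Then
$f_a=\varphi_a\circ g_a\circ\varphi_b^{-1}$ is a bi-Lipschitz bijection of $K^n$ which maps $X_b$ onto $X_a$. Refine the partition by applying
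Lemma~\ref{le:continuous} to $(a,z)\mapsto(f_a(z),f_a^{-1}(z))$. On each new piece, $h_a=f_a\circ f_{a_0}^{-1}$ has the required properties.
\end{proof}

\end{document}
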